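\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title{Near-Ramanujan factors of regular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine how good an expander of fixed degree $k\geq 3$ can be found as a spanning subgraph of a regular expander of large degree. Let $G$ be a $d$-regular graph of even order whose nontrivial eigenvalues are at most $\rho d$ in absolute value, where $\rho<1$ is fixed. We prove that $G$ contains $k$ edge-disjoint perfect matchings whose union has all nontrivial eigenvalues bounded by $2\sqrt{k-1}+o(1)$ if $\rho\leq 1/\sqrt{k-1}$, and by $(k-1)\rho+1/\rho+o(1)$ otherwise. The error tends to zero as $d\to\infty$, uniformly in the number of vertices. Both bounds are best possible.
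\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main result}
For a regular graph $G$ with adjacency eigenvalues $\lambda_1(G)\geq\cdots\geq\lambda_n(G)$, let $\lambda(G)=\max_{j\geq 2}|\lambda_j(G)|$. By the Alon--Boppana bound \cite{Ni}, large $k$-regular graphs satisfy $\lambda\geq 2\sqrt{k-1}-o(1)$. Friedman's solution of Alon's conjecture shows that this is attained inside the complete graph.

\begin{theorem}[Friedman \cite{Fr}]\label{friedman}
Let $k\geq 3$ and $\epsilon>0$. If $n$ is even and sufficiently large, then $K_n$ contains $k$ edge-disjoint perfect matchings whose union $H$ satisfies $\lambda(H)\leq 2\sqrt{k-1}+\epsilon$.
\end{theorem}

Exact Ramanujan graphs of every degree were later obtained by Marcus, Spielman and Srivastava from perfect matchings of $K_{n,n}$, with multiple edges allowed \cite{MSS4}, and by Huang, McKenzie and Yau in the non-bipartite case \cite{HMY}.

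We ask what remains of Theorem~\ref{friedman} when $K_n$ is replaced by an arbitrary regular expander $G$, which may be very sparse. Does $G$ contain a near-Ramanujan spanning subgraph of each fixed degree? Does it at least contain three perfect matchings whose union is an expander? This is an unweighted, fixed-degree form of the question of Batson, Spielman and Srivastava \cite{BSS} of how close sparsifiers can come to the Ramanujan bound. We do not know a source that records this form as a conjecture.

Earlier results lose constant factors. Frieze and Molloy \cite{FM} split an expander into two expanders using the local lemma. The sparsifiers of \cite{BSS} are weighted and use twice as many edges as a Ramanujan graph of the same quality. The solution of the Kadison--Singer problem \cite{MSS2} gives unweighted subgraphs of degree about $k$ with spectral error $O(\sqrt k)$; see \cite{JSS,Ka} for recent developments. Such an estimate is informative only when $k$ is large in terms of the spectral gap of $G$. Becchetti \emph{et al.} \cite{BCNPT} find expanders of large constant degree inside dense expanders. For $k=2$ the best spanning subgraph is a Hamilton cycle, and one exists when $\lambda(G)/\lambda_1(G)$ is below a small constant, by Dragani\'c \emph{et al.} \cite{DMMPS}. Here we give the asymptotically exact answer for every $k\geq 3$ and every spectral gap, when $G$ has large degree.

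In Section~\ref{sforest} we introduce a symmetric matrix which depends linearly on a fractional matching and detects eigenvalues beyond the Ramanujan bound. On a forest, certain diagonal blocks of its inverse vanish. In Section~\ref{sround} we use this to round locally defined random matchings. The vanishing blocks make the relevant traces so small that the constants in the higher rank Kadison--Singer theorem no longer matter. Section~\ref{ssample} contains two sampling lemmas. We construct almost perfect matchings in Section~\ref{salmost} and complete them in Section~\ref{sproof}. The lower bound is proved in Section~\ref{ssharp}. \\[1ex]

Graphs are finite and simple. For $k\geq 3$ and $-1\leq t\leq 1$, define
$$
b_k(t)=\begin{cases}
2\sqrt{k-1}, &\mbox{ if } t\leq 1/\sqrt{k-1},\\
(k-1)t+1/t, &\mbox{ if } t\geq 1/\sqrt{k-1}.
\end{cases}
$$
This function is continuous and nondecreasing, and $b_k(t)<k$ for $t<1$.

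\begin{theorem}\label{main}
For all $k\geq 3$ and $\epsilon,\gamma\in(0,1)$ there is a number $d_0$ with the following property. Let $G$ be a $d$-regular graph on an even number $n$ of vertices, with $d\geq d_0$ and $\lambda(G)\leq(1-\gamma)d$. Then $G$ contains $k$ edge-disjoint perfect matchings whose union $H$ satisfies
$$
-b_k\!\left(-\frac{\lambda_j(G)}{d}\right)-\epsilon\ \leq\ \lambda_j(H)\ \leq\ b_k\!\left(\frac{\lambda_j(G)}{d}\right)+\epsilon,\qquad 1\leq j\leq n.
$$
In particular $\lambda(H)\leq b_k(\lambda(G)/d)+\epsilon$.
\end{theorem}

The number $d_0$ does not depend on $n$. The case $G=K_n$ is Theorem~\ref{friedman}, which we do not use, and the same conclusion holds whenever $\lambda(G)\leq d/\sqrt{k-1}$. For $k=3$ we find that every regular expander of large degree and even order contains three perfect matchings whose union is an expander. We do not remove the error $\epsilon$, but the function $b_k$ cannot be improved.

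\begin{theorem}\label{sharp}
Let $k\geq 3$, $0<\rho<1$ and $\epsilon>0$. For arbitrarily large $d$ there is a $d$-regular graph $G$ of even order, with $\lambda(G)\leq\rho d$, in which every $k$-regular spanning subgraph $H$ has $\lambda(H)\geq b_k(\rho)-\epsilon$.
\end{theorem}

The transition at $1/\sqrt{k-1}$ is the Kesten--Stigum threshold, which is familiar from the non-backtracking spectrum of random block models \cite{BLM}.

We write $A_G$ for the adjacency matrix of $G$, and $n_+(K)$ for the number of positive eigenvalues of a real symmetric matrix $K$. The Loewner order is denoted by $\preceq$. For a set $X$ of indices, $\one_X$ is its indicator vector, $I_X=\diag(\one_X)$, and $K_{XX}$ is the corresponding principal submatrix.

\section{Non-backtracking matrices on forests}\label{sforest}
Fix $k\geq 3$, and let
$$
u_*=\frac1{\sqrt{k-1}},\qquad z(u)=\frac1u+(k-1)u.
$$
The function $z$ is strictly decreasing on $(0,u_*]$. We have $b_k(t)=z(u_*)$ for $t\leq u_*$, and $b_k(t)=z(1/((k-1)t))$ for $t\geq u_*$. In Sections~\ref{sforest}--\ref{salmost}, $\UU$ is a fixed nonempty finite subset of $[1/k,u_*)$, and all constants may depend on $k$ and $\UU$.

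A \emph{colored graph} on $V$ is a graph whose edges have colors in $[k]=\{1,\ldots,k\}$. The coloring need not be proper. The elements of $V\times[k]$ are called \emph{stubs}. The \emph{stub graph} joins $(a,i)$ to $(b,i)$ whenever $ab$ is an edge of color $i$.

Define $Q:\RR^{V\times[k]}\to\RR^V$ by $(Qv)_a=\sum_i v_{(a,i)}$, so that $QQ^T=kI$. The matrix $C=Q^TQ-I$ joins distinct stubs at the same vertex, and
$$
C^{-1}=\frac{Q^TQ}{k-1}-I.
$$
For a symmetric matrix $W$ indexed by the stubs, with $\|W\|\leq 1$, let
$$
K_u(W)=C^{-1}-uW,\qquad B_u(W)=z(u)I-Q(uI+W)(I+uW)^{-1}Q^T.
$$
If $H$ is a properly colored graph, then its stub graph is a matching. For the adjacency matrix $W$ of this matching and $\sigma=\pm1$,
\begin{equation}\label{bethe}
B_u(\sigma W)=z(u)I-\sigma A_H-u\diag(k-\deg_H),
\end{equation}
since $(u+w)/(1+uw)$ takes the values $-1,u,1$ at $w=-1,0,1$. Up to a scalar, \eqref{bethe} is the matrix in the Ihara--Bass formula \cite{Ba}, also known as the Bethe Hessian \cite{SKZ}.

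\begin{lemma}\label{inertia}
If $1/k\leq u\leq u_*$ and $|\theta|\leq 1/20$, then
$$
n_+(K_u(W)+\theta I)=n_+(B_u(W)+E)
$$
for a symmetric matrix $E$ with $\|E\|\leq 20k^2|\theta|$.
\end{lemma}
\begin{proof}
Since $1-u>0.29$, the matrix $N=(1-\theta)I+uW$ is positive definite, and $\|N^{-1}-(I+uW)^{-1}\|\leq 20|\theta|$. The matrices $N^{-1/2}Q^TQN^{-1/2}$ and $QN^{-1}Q^T$ have the same nonzero eigenvalues. Hence
$$
n_+(K_u(W)+\theta I)=n_+\!\left(\frac{Q^TQ}{k-1}-N\right)=n_+\big(QN^{-1}Q^T-(k-1)I\big).
$$
The identity $(1/u-u)/(1+uw)=1/u-(u+w)/(1+uw)$ gives
$$
(1/u-u)\big(Q(I+uW)^{-1}Q^T-(k-1)I\big)=B_u(W).
$$
It remains to note that $0<1/u-u\leq k$ and $\|Q\|^2=k$.
\end{proof}

Fix $0<c\leq 1/40$ such that $40k^2c<z(u)-z(u_*)$ for all $u\in\UU$.

\begin{lemma}\label{forest}
Let $\Gamma$ be the stub graph of a colored forest, and let $W$ be symmetric and supported on the edges of $\Gamma$, with $\|W\|\leq 1$. Let $K=K_u(W)+\Theta$, where $u\in\UU$ and $0\preceq\Theta\preceq cI$. Then
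\begin{enumerate}
\item $K$ has no eigenvalue in $[-2c,2c]$;
\item $(K^{-1})_{XX}\preceq 0$ whenever $X$ lies in one component of $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The entries of $(WC)^\ell$ are sums over walks of length $\ell$ in the forest in which consecutive edges have different colors. These walks do not backtrack, so $WC$ is nilpotent. Thus $K_t(W)$ is invertible for every real $t$, with
\begin{equation}\label{walks}
K_t(W)^{-1}=\sum_{\ell\geq 0}t^\ell C(WC)^\ell.
\end{equation}

(1). By continuity $n_+(K_{u_*}(W))=n_+(C^{-1})=|V|$, so $B_{u_*}(W)\succ 0$ by Lemma~\ref{inertia}. For $|w|\leq 1$ the function $u\mapsto(u+w)/(1+uw)$ is nondecreasing. Therefore $B_u(W)\succ(z(u)-z(u_*))I$. By Lemma~\ref{inertia} with $\theta=-2c$, the matrix $K_u(W)$ has $|V|$ eigenvalues greater than $2c$. Restriction to $\ker Q$ shows that its other $(k-1)|V|$ eigenvalues are at most $u-1<-3c$. Adding $\Theta$ raises each eigenvalue by an amount between $0$ and $c$.

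(2). All stubs in $X$ have the same color, say $i$, so $C_{XX}=0$. A walk of positive length contributing to the $X\times X$ block of \eqref{walks} is a path in the forest whose first edge does not have color $i$. But the unique path between two vertices underlying $X$ has only edges of color $i$. Hence $(K_u(W)^{-1})_{XX}=0$. By (1), $R(t)=(K_u(W)+t\Theta)^{-1}$ is defined for $0\leq t\leq 1$, and $R'(t)=-R(t)\Theta R(t)\preceq 0$.
\end{proof}

\begin{lemma}\label{stable}
Let $K$ be symmetric and invertible, and let $R\succ 0$ be a matrix indexed by $X$ with $(K^{-1})_{XX}\prec R$. If $\Xi$ is symmetric and supported on $X\times X$, and $\Xi_{XX}\prec R^{-1}$, then $n_+(K-\Xi)\geq n_+(K)$.
\end{lemma}
\begin{proof}
For large $t$ the matrix $N=R\oplus tI$ satisfies $K^{-1}\prec N$. The inverse of $N^{1/2}KN^{1/2}$ is then $\prec I$, so all positive eigenvalues of $N^{1/2}KN^{1/2}$ exceed $1$. Since $N^{1/2}\Xi N^{1/2}\prec I$, the lemma follows from Weyl's inequality.
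\end{proof}

\section{Rounding local random matchings}\label{sround}
The next theorem is due to Marcus, Spielman and Srivastava \cite{MSS2} in rank one. We need its extension to arbitrary rank, by Cohen \cite{Co} and Br\"and\'en \cite[Theorems 6.1 and 1.4]{Br}.

\begin{theorem}[\cite{MSS2,Co,Br}]\label{KS}
Let $Y_1,\ldots,Y_m$ be independent random positive semidefinite matrices, each taking finitely many values. If $\sum_i\EE Y_i=I$ and $\tr\EE Y_i\leq\tau$ for all $i$, then $\sum_iY_i\preceq(1+\sqrt\tau)^2I$ with positive probability.
\end{theorem}

\begin{corollary}\label{KSc}
If instead $\sum_i\EE Y_i\preceq\mu I$, then with positive probability
$$
\sum_i(Y_i-\EE Y_i)\preceq(2\sqrt{\mu\tau}+\tau)I.
$$
\end{corollary}
\begin{proof}
Add deterministic positive semidefinite matrices of trace at most $\tau$ so that the expectations sum to $\mu I$, and divide by $\mu$.
\end{proof}

We identify a matching in a stub graph with its adjacency matrix $W$. Then $F(W)=I-\diag(W\one)$ is the projection onto the unmatched stubs.

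\begin{definition}
Let $\omega=(\omega_e)$ be independent, finitely valued random variables indexed by the edges of a stub graph $\Gamma$. A random matching $W(\omega)$ in $\Gamma$ is \emph{$r$-local} if the presence of each edge depends only on the variables at edges within distance $r$ of it in $\Gamma$.
\end{definition}

\begin{theorem}\label{round}
For all $\Delta,r\geq 1$ and $0<\theta\leq c$ there are numbers $g$ and $d_1$ with the following property. Let $G'$ be a colored graph of maximum degree at most $\Delta$ and girth greater than $g$, and let $W$ be an $r$-local random matching in its stub graph. Let $Z$ be a symmetric matrix indexed by the stubs, with $\|Z\|\leq 1$, whose columns have squared norm at most $1/d_1$. Then some outcome $\omega$ satisfies
\begin{align}
n_+\big(K_u(\sigma W(\omega))+\theta I\big)&\geq n_+\big(K_u(\sigma\EE W)\big)\quad\mbox{for all } u\in\UU,\ \sigma=\pm1,\label{r1}\\
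ZF(W(\omega))Z&\preceq ZF(\EE W)Z+\theta I.\label{r2}
\end{align}
\end{theorem}
\begin{proof}
For an edge $e$ of the stub graph $\Gamma$, let $X_e$ be the set of stubs within distance $r+1$ of $e$ in $\Gamma$. Choose $\nu=\nu(\Delta,r)$ so that $|X_e|\leq\nu$ and each stub lies in at most $\nu$ of the sets $X_e$. The other constants are chosen in the following order.
\begin{itemize}
\item Let $\beta=\theta/(2\nu)$ and $\mu=2/\beta$. Choose $\eta>0$ so small that $\tau=17|\UU|\nu\eta$ satisfies $2\sqrt{\mu\tau}+\tau<1$.
\item Let $f(x)=1/x$ for $|x|\geq c$, and $f(x)=x/c^2$ for $|x|\leq c$. Choose a polynomial $q$ with $|f-q|\leq\eta$ on $[-2,2]$.
\item Partition the edges of $\Gamma$ into $N$ classes so that, for distinct $e,e'$ in a class, the vertex sets underlying $X_e$ and $X_{e'}$ are at distance greater than $\deg q$ in $G'$. By greedy coloring we may take $N=N(\Delta,r,\deg q)$. Let $\delta=\theta/(2N)$ and $d_1=1/(\delta\eta)$.
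\item Let $\varphi\geq 0$ be continuous, equal to $1$ on $[-c,c]$ and to $0$ outside $[-2c,2c]$. Choose a polynomial $q_1$ with $|\varphi-q_1|\leq\delta\eta/2$ on $[-2,2]$. Let $L=\max(\deg q,\deg q_1)$ and $g=2(L+r)+6$.
\end{itemize}

We fix the variables one class at a time. Let $W_t$ be the expectation of $W$ given the values chosen in the first $t$ classes, and let
$$
\Theta_t=t\delta I+\beta\sum_e I_{X_e}\preceq\theta I,
$$
where $e$ runs over those classes. We will arrange that $n_+(K_u(\sigma W_t)+\Theta_t)$ never decreases.

Consider class $t+1$. From now on $e$ runs over this class, and $X$ is the disjoint union of the sets $X_e$. By locality,
$$
W_{t+1}-W_t=\sum_e D_e,
$$
where $D_e$ is a function of $\omega_e$ alone. It has mean zero, is supported on $X_e\times X_e$, and has norm at most $2$.

Fix $u$ and $\sigma$, and let $K=K_u(\sigma W_t)+\Theta_t+\delta I$. Then $\|K\|\leq 2$, and $K$ only connects stubs at equal or adjacent vertices of $G'$. Let $K^e$ be the principal submatrix of $K$ on the stubs of all vertices within distance $L$ of those underlying $X_e$. These vertices induce a forest, so Lemma~\ref{forest} applies to $K^e$. It gives
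$$
f(K^e)_{X_eX_e}\preceq 0\qquad\mbox{and}\qquad\varphi(K^e)=0.
$$
A polynomial of degree at most $L$ has the same $X_e\times X_e$ block at $K$ as at $K^e$. Moreover $q(K)_{XX}$ is block diagonal, by the choice of the classes. Approximating twice, we obtain
\begin{equation}\label{local}
f(K)_{XX}\preceq 2\eta I,\qquad\varphi(K)_{xx}\leq\delta\eta\quad\mbox{for all } x\in X.
\end{equation}

Let $\psi(x)=-c$ for $-c<x<\delta$, and $\psi(x)=x$ otherwise. Then $\psi(K)\preceq K$ and $n_+(\psi(K))\geq n_+(K-\delta I)$. Since $1/\psi\leq f+\varphi/\delta$, \eqref{local} gives
$$
(\psi(K)^{-1})_{XX}\prec R:=3\eta I+\delta^{-1}\varphi(K)_{XX},
$$
and the diagonal entries of $R$ are at most $4\eta$. Furthermore
$$
K_u(\sigma W_{t+1})+\Theta_{t+1}=K-\Xi\succeq\psi(K)-\Xi,\qquad\mbox{where } \Xi=\sigma u\sum_eD_e-\beta I_X.
$$
Work on $\RR^X$, and put $T=(\beta I+R^{-1})^{-1/2}$. By Lemma~\ref{stable}, the number of positive eigenvalues does not decrease in this step provided that
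\begin{equation}\label{goal}
\sigma u\sum_eTD_eT\prec I.
\end{equation}
The matrices $Y_e^{u,\sigma}=T(\sigma uD_e+2I_{X_e})T$ are positive semidefinite. Since $T^2\preceq\beta^{-1}I$ and $T^2\preceq R$,
$$
\sum_e\EE Y_e^{u,\sigma}\preceq\mu I\qquad\mbox{and}\qquad\tr\EE Y_e^{u,\sigma}\leq 8\nu\eta.
$$

For \eqref{r2} we add one more block. The diagonal matrix $D_e'=-\diag(D_e\one)$ records changes in the probabilities of being unmatched. It is supported on $X_e$, with entries in $[-1,1]$. Let
$$
T'=(\beta ZI_XZ+\delta I)^{-1/2},\qquad Y_e'=T'Z(D_e'+I_{X_e})ZT'\succeq 0.
$$
Then $\sum_e\EE Y_e'\preceq\beta^{-1}I$ and $\tr\EE Y_e'\leq\nu/(\delta d_1)=\nu\eta$.

Apply Corollary~\ref{KSc} to the independent matrices $Y_e'\oplus\bigoplus_{u,\sigma}Y_e^{u,\sigma}$, whose expected traces are at most $\tau$. We get values of the $\omega_e$ for which \eqref{goal} holds for all $u$ and $\sigma$, and for which
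$$
Z\big(F(W_{t+1})-F(W_t)\big)Z\preceq\beta ZI_XZ+\delta I.
$$
After $N$ steps we have \eqref{r1}. Summing the last inequality over the classes gives \eqref{r2}, since $\beta\nu+N\delta=\theta$.
\end{proof}

\section{Sampling edges and vertices}\label{ssample}
In this section $G$ is a $d$-regular graph on $V$, and $P=A_G/d$. We follow the method of Frieze and Molloy \cite{FM} and of Bilu and Linial \cite{BL}, in which the local lemma is applied to connected sets. Recall that in a graph of maximum degree $\Delta$, a vertex lies in at most $(e\Delta)^m$ connected sets of size $m$.

\begin{lemma}\label{LLL}
Let $\Lambda\geq 1$. Suppose that each event $A$ in a finite family has a size $m(A)\geq 1$, and depends on at most $\Lambda m(A)$ members of a family of independent variables. Suppose also that, for each variable, the events depending on it satisfy
$$
\sum_A e^{m(A)}\PP[A]\leq\frac1{2\Lambda}.
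$$
Then with positive probability none of the events occurs.
\end{lemma}
\begin{proof}
Let $x_A=e^{m(A)}\PP[A]\leq 1/2$. The product of $1-x_B$ over the events $B$ sharing a variable with $A$ is at least $\exp(-2\sum_Bx_B)\geq e^{-m(A)}$. This verifies the hypothesis of the Lov\'asz local lemma \cite[Lemma 5.1.1]{AS}.
\end{proof}

\begin{lemma}[\cite{BL}]\label{BL}
Let $M$ be a symmetric matrix whose rows have $\ell_1$ norm at most $4$, and let $0<\kappa\leq 1$. If $|\one_S^TM\one_T|\leq\kappa(|S|+|T|)$ for all $S,T$, then $\|M\|=O(\kappa^{1/3})$.
\end{lemma}
\begin{proof}
Since also $|\one_S^TM\one_T|\leq 4\min(|S|,|T|)$, we have $|\one_S^TM\one_T|\leq\alpha\sqrt{|S||T|}$ for all $S,T$, with $\alpha=\sqrt{8\kappa}$. By \cite[Lemma 3.3]{BL}, this implies $\|M\|=O(\alpha(1+\log(4/\alpha)))$.
\end{proof}

\begin{lemma}\label{edges}
For each $0<\beta<1$ there is a number $D_0$ with the following property. If $D\geq D_0$, $g\geq 3$, and $d$ is large in terms of $k$, $D$ and $g$, then $G$ has a colored spanning subgraph of girth greater than $g$ whose stub graph $\Gamma$ has all degrees in $[(1-\beta)D,(1+\beta)D]$ and satisfies
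$$
\|A_\Gamma/D-P\otimes I_k\|\leq\beta.
$$
\end{lemma}
\begin{proof}
We first describe one step. Let $s$ be large, let $\Gamma$ be any graph of maximum degree at most $2s$, and let $(\log s)^4\leq s'\leq s$. Form $\Gamma'$ by keeping each edge independently with probability $s'/s$. Put $M=A_{\Gamma'}/s'-A_\Gamma/s$ and $\kappa=(s')^{-1/4}$. The bad events are
\begin{itemize}
\item $|(M\one)_x|>\kappa$ for a vertex $x$, of size $1$;
\item $|\one_S^TM\one_T|>\kappa m$, of size $m$, where $S\cup T$ is connected and has $m$ elements.
\end{itemize}
By Bernstein's inequality, an event of size $m$ has probability at most
$$
2\exp(-\Omega(\kappa^2s'm))\leq 2\exp(-\Omega(m\log^2s)).
$$
It depends on at most $2sm$ edges, and each edge is involved in $(O(s))^m$ events of size $m$. So the sum in Lemma~\ref{LLL} is at most $s^{-2}$, and the lemma applies with $\Lambda=2s$. If no bad event occurs, then summing over the components of $S\cup T$ gives $|\one_S^TM\one_T|\leq\kappa|S\cup T|$ for all $S,T$. Thus $\|M\|=O((s')^{-1/12})$ by Lemma~\ref{BL}, applied to $M/2$.

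Start from $k$ disjoint copies of $G$ on $V\times[k]$ and $s_0=d$. Repeat the step with $s_{j+1}=\max(D,(\log s_j)^4)$ until $D$ is reached. The numbers $s_j$ at least halve in every step but the last. The total error, in norm and in each normalized degree, is therefore $O(D^{-1/12})$, which is at most $\beta$ for large $D$.

In the first step $s_1=(\log d)^4$, and we add further bad events of size $1$. They say that two copies of one edge of $G$ are kept (the case $\ell=2$), or that $\ell$ edges projecting onto an $\ell$-cycle of $G$ are kept, where $3\leq\ell\leq g$. Such an event has probability $(s_1/d)^\ell$, and each edge is involved in at most $k^\ell d^{\ell-2}$ of them. Their contribution to the sum in Lemma~\ref{LLL} is $O_{k,g}(s_1^g/d^2)=o(1/d)$, so they may be avoided as well.
\end{proof}

\begin{lemma}\label{vertices}
Let $\nu\geq 1$ and $\tau>0$, and let $d$ be large in terms of $k$, $\nu$ and $\tau$. Consider $2k$ random vectors $\xi\in[-1,1]^V$ of mean zero, all functions of one finite family of independent variables. Suppose that, in each vector, every coordinate depends on at most $\nu$ variables and every variable affects at most $\nu$ coordinates. Then with positive probability all $2k$ vectors satisfy
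$$
\|P\xi\|_\infty\leq\tau\qquad\mbox{and}\qquad\|P\diag(\xi)P\|\leq\tau.
$$
\end{lemma}
\begin{proof}
Let $\kappa>0$ be small in terms of $\tau$, and let $q=d^{-1/2}$. For $S\subseteq V$, let $h_S=\min(P\one_S/q,\,2)$, taken coordinatewise. For each vector $\xi$, the bad events are $|(P\xi)_a|>\tau$, of size $1$, and the failure of
\begin{equation}\label{profile}
\Big|\sum_a\xi_ah_S(a)h_T(a)\Big|\leq\frac{\kappa|S\cup T|}{q},
\end{equation}
of size $m=|S\cup T|$, where $S\cup T$ is connected in the square of $G$. The squares of the coefficients in \eqref{profile} sum to at most $8m/q$. By the bounded differences inequality, every bad event of size $m$ has probability at most $2\exp(-\Omega_{\nu,\tau}(m\sqrt d))$. It depends on at most $\nu dm$ variables, and each variable is involved in $d^{O(m)}$ events of size $m$. Hence Lemma~\ref{LLL} applies. Fix an outcome in which no bad event occurs. Different components of $S\cup T$ in the square of $G$ have disjoint neighborhoods in $G$, so \eqref{profile} holds for all $S,T$.

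Given $S$ and $T$, form independent random subsets $S'\subseteq S$ and $T'\subseteq T$ by keeping each element with probability $q$. The variable $Y=(P\one_{S'})_a/q$ has mean $(P\one_S)_a\leq 1$ and variance at most $q(P\one_S)_a$. Since $\max(Y-2,0)\leq(Y-\EE Y)^2$,
$$
(1-q)P\one_S\leq\EE h_{S'}\leq P\one_S,
$$
and likewise for $T$. Taking expectations in \eqref{profile} for $S'$ and $T'$ gives
$$
|\one_S^TP\diag(\xi)P\one_T|\leq\kappa(|S|+|T|)+2q|S|.
$$
Lemma~\ref{BL} completes the proof.
\end{proof}

\section{Almost perfect matchings}\label{salmost}
The result of this section requires no expansion. Let $\rho_1\geq\cdots\geq\rho_n$ be the eigenvalues of $P=A_G/d$. For $\alpha>0$, put
$$
m_\alpha(u,\sigma)=\#\left\{j:\sigma u\rho_j\leq\frac1{k-1}-\alpha\right\}.
$$

\begin{theorem}\label{almost}
Let $\alpha,\theta_0,p>0$ and $g_0\geq 3$, and let $d$ be large in terms of these numbers. Then every $d$-regular graph $G$ contains edge-disjoint matchings $M_1,\ldots,M_k$, whose union $H_0$ has girth greater than $g_0$, such that
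\begin{enumerate}
\item for all $u\in\UU$ and $\sigma=\pm1$, the matrix
$$
(z(u)+\theta_0)I-\sigma A_{H_0}-u\diag(k-\deg_{H_0})
$$
has at least $m_\alpha(u,\sigma)$ positive eigenvalues;
\item for each $i$, the set $U_i$ of vertices missed by $M_i$ satisfies $\|PI_{U_i}\|^2\leq p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $\beta=\min(\alpha,p,1)/4$ and $\theta=\min(c,\,p/4,\,\theta_0/(20k^2))$. Take an integer $D\geq\max(D_0(\beta),\beta^{-2})$, and let $r=4D$. Let $g\geq\max(g_0,2r+2)$ be large enough for Theorem~\ref{round} with $\Delta=2kD$, and let $\Gamma$ be given by Lemma~\ref{edges}.

We construct an $r$-local random matching containing each edge of $\Gamma$ with probability exactly $w=(1-2\beta)/D$. The construction is the rounding rule for trees used in online edge coloring, see \cite{KLSST}. Assign the edges of $\Gamma$ to rounds $1,\ldots,r$ so that adjacent edges get different rounds. For a stub $x$, let
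$$
\pi_t(x)=1-w\cdot\#\{\mbox{edges at $x$ in rounds before $t$}\}\geq\beta.
$$
For an edge $e=xy$ in round $t$, let $\omega_e$ be a Bernoulli variable with mean $w/(\pi_t(x)\pi_t(y))\leq 1$. Go through the rounds in order, and accept $e$ if $\omega_e=1$ and both its ends are still unmatched.

Whether $x$ is unmatched before round $t$ depends only on edges that lie on paths from $x$ with decreasing rounds, all less than $t$. Hence the matching $W$ is $r$-local. By the girth assumption, these sets of edges are disjoint for the two ends of an edge in round $t$. By induction on $t$, the two ends are unmatched independently with probabilities $\pi_t(x)$ and $\pi_t(y)$, and the edge is accepted with probability $w$. Consequently
$$
\|\EE W-P\otimes I_k\|\leq 3\beta<\alpha\qquad\mbox{and}\qquad F(\EE W)\preceq 3\beta I.
$$

If $Pv=\rho_jv$, then $v\otimes\one$ is an eigenvector of $K_u(\sigma P\otimes I_k)$ with eigenvalue $1/(k-1)-\sigma u\rho_j$. Therefore $n_+(K_u(\sigma\EE W))\geq m_\alpha(u,\sigma)$. Apply Theorem~\ref{round} with $Z=P\otimes I_k$, whose columns have squared norm $1/d$. Let $M_i$ consist of the accepted edges of color $i$ in the resulting outcome. Statement (1) follows from \eqref{r1}, Lemma~\ref{inertia} and \eqref{bethe}. By \eqref{r2} we have $PI_{U_i}P\preceq(3\beta+\theta)I\preceq pI$, which is (2).
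\end{proof}

\section{Proof of the main theorem}\label{sproof}
We complete the matchings by releasing a sparse, well separated set of vertices and matching them anew. The following lemma supplies most of the new edges.

\begin{lemma}\label{tutte}
Let $0<\gamma\leq 1$, $\zeta=\gamma/100$ and $\Delta\geq 1000/\gamma^2$. Suppose that a graph of even order has all degrees in $[(1-\zeta)\Delta,(1+\zeta)\Delta]$, and that its adjacency matrix $A$ satisfies
\begin{equation}\label{gap}
|v^TAv|\leq(1-\gamma/2)\Delta\|v\|^2\qquad\mbox{for all } v\perp\one.
\end{equation}
Then the graph has a perfect matching.
\end{lemma}
\begin{proof}
Otherwise, by Tutte's theorem, deleting some set $S$ leaves at least $|S|+2$ components. If a component $Y$ sends fewer than $\gamma\Delta|Y|/3$ edges to $S$, then $\one_Y^TA\one_Y>(1-\gamma/2)\Delta|Y|$. There is at most one such component, since a combination of two indicator vectors would violate \eqref{gap}. In particular $S\neq\emptyset$.

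Choose $|S|$ components, each sending at least $\gamma\Delta|Y|/3$ edges to $S$. A chosen component with $|Y|\geq 6/\gamma$ sends at least $2\Delta$ edges to $S$. In a smaller one, each vertex sends at least $(1-\zeta)\Delta-6/\gamma\geq(1-2\zeta)\Delta$. Let $X$ be the union of the chosen singleton components, and write $|X|=(1-y)|S|$. Counting edges into $S$ gives $(1-2\zeta)(1+y)\leq 1+\zeta$, so $y\leq 4\zeta$.

Take $S'\subseteq S$ with $|S'|=|X|$. Then
$$
\one_X^TA\one_{S'}\geq(1-\zeta)\Delta|X|-(1+\zeta)\Delta y|S|\geq(1-6\zeta)\Delta|X|,
$$
and hence $\one_{S'}^TA\one_{S'}\leq 7\zeta\Delta|X|$. Since $X$ is independent, $v=\one_X-\one_{S'}$ satisfies $v^TAv\leq-(1-10\zeta)\Delta\|v\|^2$. This contradicts \eqref{gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For each $t\in[-1,1]$ there is a number $u\in[1/k,u_*)$ with $ut<1/(k-1)$ and $z(u)<b_k(t)+\epsilon/2$. Both inequalities persist near $t$. By compactness we may fix a finite set $\UU$ and $\alpha>0$ so that, for every $t\in[-1,1]$, some $u\in\UU$ satisfies
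\begin{equation}\label{grid}
ut\leq\frac1{k-1}-\alpha\qquad\mbox{and}\qquad z(u)\leq b_k(t)+\frac\epsilon2.
\end{equation}
Choose an integer $L\geq 2$ with $2k/L^2\leq\epsilon/4$, and put
$$
\kappa=\frac{\gamma}{500},\quad\nu=2k^{2L+2},\quad\eta=\frac\kappa\nu,\quad\tau=\Big(\frac{\kappa\eta}2\Big)^2,\quad p=\Big(\frac{\kappa\eta}3\Big)^2,\quad\Delta=\eta d.
$$
Let $M_i$, $U_i$ and $H_0$ be given by Theorem~\ref{almost} with $\theta_0=\epsilon/4$ and $g_0=2L$.

\smallskip
\emph{Releasing vertices.} A \emph{unit of color $i$} is an edge of $M_i$ or a vertex of $U_i$. Thus every vertex lies in exactly one unit of each color. Two different units \emph{conflict} if they are within distance $2L$ in $H_0$. Each unit conflicts with at most $\nu$ others. Mark the units independently with probability $\eta$, and \emph{release} a marked unit if it conflicts with no other marked unit. Let $R_i$ be the set of vertices in released units of color $i$. Form $R_i'\subseteq R_i$ by keeping each vertex independently with probability $\kappa$.

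Each vertex belongs to $R_i$ with probability in $[(1-\kappa)\eta,\eta]$. Apply Lemma~\ref{vertices}, with $2\nu+2$ in place of $\nu$, to the centered indicator vectors of the sets $R_i$ and $R_i'$. In the resulting outcome every vertex of $G$ has
\begin{itemize}
\item between $(1-2\kappa)\Delta$ and $(1+\kappa)\Delta$ neighbors in $R_i$, and
\item between $\kappa\Delta/2$ and $2\kappa\Delta$ neighbors in $R_i'$.
\end{itemize}
Moreover $PI_{R_i}P\preceq\eta P^2+\tau I$.

Let $P_0=P-\one\one^T/n$, so that $\|P_0\|\leq 1-\gamma$, and let $\Phi=P_0(|P_0|+\sqrt\tau I)^{-1/2}$. We have $\Phi^2\preceq|P_0|\preceq\Phi^2+\sqrt\tau I$. Also $\Phi=\Psi P$ for a symmetric matrix $\Psi$ which commutes with $P$ and has $\|\Psi\|^2\leq\tau^{-1/2}$. Hence
$$
\|I_{R_i}\Phi^2I_{R_i}\|=\|\Phi I_{R_i}\Phi\|\leq\eta(1-\gamma)+\sqrt\tau.
$$
It follows that, for every $v\perp\one$ supported on $R_i$,
\begin{equation}\label{induced}
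|v^TA_Gv|\leq d\,v^T|P_0|v\leq(1-\gamma+\kappa)\Delta\|v\|^2.
\end{equation}

\smallskip
\emph{Completing the matchings.} Delete the released edges from the matchings, and let $H_1$ be the union of what remains. The vertices now missed in color $i$ are those of $U_i\cup R_i$. We treat the colors in turn, using only edges that are neither in $H_0$ nor chosen for an earlier color. This excludes at most $2k$ edges at each vertex.

Let $X\subseteq U_i\setminus R_i$, and let $Y$ be its set of available neighbors in $R_i'$. For large $d$, Theorem~\ref{almost}~(2) gives
$$
\frac{\kappa\Delta}3|X|\leq d\,\one_Y^TP\one_X\leq d\sqrt{p|X||Y|},
$$
so $|Y|\geq|X|$. By Hall's theorem we may match $U_i\setminus R_i$ into $R_i'$.

The vertices still missed form a subset of $R_i$ which contains $R_i\setminus R_i'$, and their number is even. The available edges among them form a graph with degrees in $[(1-5\kappa)\Delta,(1+\kappa)\Delta]$. By \eqref{induced}, this graph satisfies \eqref{gap} for large $d$. Lemma~\ref{tutte} completes color $i$.

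We obtain $k$ edge-disjoint perfect matchings. Let $H\supseteq H_1$ be their union. Every new edge of color $i$ has an end in $R_i$.

\smallskip
\emph{Estimating the eigenvalues.} It is known that surgery at distant places in a graph of high girth can be done with little effect on the extreme eigenvalues \cite{AGS,Al}. We use the IMS localization formula, see \cite{Si}. Fix $u\in\UU$ and $\sigma=\pm1$. Let $R$ be the union of the sets $R_i$, which are disjoint, and put
\begin{align*}
B^0&=z(u)I-\sigma A_{H_0}-u\diag(k-\deg_{H_0}),\\
B^1&=z(u)I-\sigma A_{H_1}-u\diag(k-\deg_{H_1})-(1/u-u)I_R.
\end{align*}
Apply the inequality
\begin{equation}\label{amgm}
2|v_av_b|\leq uv_a^2+v_b^2/u
\end{equation}
to each new edge $ab$ of color $i$, with $b\in R_i$. A vertex plays the role of $b$ at most once, and only if it lies in $R$. Therefore $z(u)I-\sigma A_H\succeq B^1$.

Let $\Lambda$ be the set of vertices at distance less than $L$ from $R$ in $H_0$. By the girth and separation conditions, $\Lambda$ induces a forest in $H_0$ with one tree for each released unit. Hence it induces a forest in $H_1$ with exactly one vertex of $R$ in each component. Root each component at that vertex, and apply \eqref{amgm} to its edges, with $a$ the parent of $b$. Together with the two diagonal terms subtracted in $B^1$, each vertex is charged at most $(k-1)u+1/u=z(u)$. Thus $B^1$ is nonnegative on vectors supported on $\Lambda$. On vectors that vanish on $R$, the forms $B^1$ and $B^0$ agree.

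Let $\phi_a=\frac\pi2\min(1,\dist_{H_0}(a,R)/L)$. For $v\in\RR^V$, put $v'_a=v_a\sin\phi_a$ and $v''_a=v_a\cos\phi_a$. Then $v'$ vanishes on $R$, $v''$ is supported on $\Lambda$, and
\begin{align*}
v^TB^1v&=(v')^TB^1v'+(v'')^TB^1v''+\sum_{a,b}B^1_{ab}v_av_b\big(1-\cos(\phi_a-\phi_b)\big)\\
&\geq(v')^TB^0v'-\frac{2k}{L^2}\|v\|^2.
\end{align*}
By Theorem~\ref{almost}~(1), the form $B^0+\frac\epsilon4I$ is nonnegative on a subspace of dimension $m_\alpha(u,\sigma)$. The preimage of this subspace under $v\mapsto v'$ has at least the same dimension, and on it
$$
\sigma v^TA_Hv\leq(z(u)+\epsilon/2)\|v\|^2.
$$

Given $j$, choose $u$ as in \eqref{grid} for $t=\rho_j$. Then $m_\alpha(u,1)\geq n-j+1$, and the minimax principle gives $\lambda_j(H)\leq b_k(\rho_j)+\epsilon$. Choosing $u$ for $t=-\rho_j$ instead, we have $m_\alpha(u,-1)\geq j$, and so $\lambda_j(H)\geq-b_k(-\rho_j)-\epsilon$. All the requirements on $d$ depended only on $k$, $\epsilon$ and $\gamma$.
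\end{proof}

\section{Sharpness of the bound}\label{ssharp}
\begin{proof}[Proof of Theorem~\ref{sharp}]
If $\rho\leq u_*$, take a large complete graph of even order and apply the Alon--Boppana bound. Otherwise choose $u_*<t<s<\rho$ with $b_k(t)\geq b_k(\rho)-\epsilon$, and then $\ell\geq 2$ with $s^\ell>4(\ell+1)t^\ell$.

Let $m$ be large and $d=m^2$. Choose $d$ generators in $\mathbb{F}_2^m$ whose coordinates are independent, each equal to $1$ with probability $(1-s)/2$. Let $G$ be the Cayley graph. For $x\in\mathbb{F}_2^m$, let $\chi_i(x)=(-1)^{x_i}$ and $h(x)=\frac1m\sum_i\chi_i(x)$. By Hoeffding's inequality and the union bound, the following hold with probability tending to one.
\begin{itemize}
\item For every nonzero $y\in\mathbb{F}_2^m$, the average of $(-1)^{x\cdot y}$ over the generators $x$ is within $m^{-1/4}$ of $s^{|y|}$, where $|y|$ is the Hamming weight.
\item For $1\leq j\leq\ell$, every sum $x$ of $j$ generators with distinct indices satisfies $|h(x)-s^j|\leq m^{-1/4}$.
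\end{itemize}
By the second property the generators are distinct and nonzero, so $G$ is simple and $d$-regular. By the first, $\lambda(G)\leq\rho d$. Repeated generators cancel in pairs and $h(0)=1$, so the ends $a,b$ of any walk of length $\ell$ in $G$ satisfy $h(a+b)\geq s^\ell/2$.

Let $H$ be a $k$-regular spanning subgraph of $G$, and let $A_\ell$ be the matrix counting non-backtracking walks of length $\ell$ in $H$. Then
\begin{equation}\label{lower}
\frac1m\sum_{i=1}^m\frac{\chi_i^TA_\ell\chi_i}{\|\chi_i\|^2}\geq k(k-1)^{\ell-1}\frac{s^\ell}2>2(\ell+1)\big((k-1)t\big)^\ell.
\end{equation}
The standard recursion for non-backtracking walks gives $A_\ell=p_\ell(A_H)-p_{\ell-2}(A_H)$. Here $p_j(\lambda)=\sum_{i=0}^j\mu_1^i\mu_2^{j-i}$, where $\mu_1,\mu_2$ are the zeros of $\mu^2-\lambda\mu+k-1$. If $|\lambda|\leq b_k(t)$, then both zeros have modulus at most $(k-1)t$.

So if $\lambda(H)\leq b_k(t)$, then the norm of $A_\ell$ on $\one^\perp$ is at most $2(\ell+1)((k-1)t)^\ell$. This contradicts \eqref{lower}, since $\chi_i\perp\one$. Hence $\lambda(H)>b_k(t)\geq b_k(\rho)-\epsilon$.
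\end{proof}

\end{document}
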